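\documentclass[11pt]{amsart}
\usepackage{amssymb,enumerate}
\usepackage[linktocpage]{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}[subsection]{Theorem}
\newtheorem{proposition}[subsection]{Proposition}
\newtheorem{corollary}[subsection]{Corollary}
\newtheorem{lemma}[subsection]{Lemma}
\theoremstyle{definition}
\newtheorem{remark}[subsection]{Remark}
\newcommand\CC{\mathbb{C}}
\newcommand\PP{\mathbb{P}}
\newcommand\QQ{\mathbb{Q}}
\newcommand\RR{\mathbb{R}}
\newcommand\ZZ{\mathbb{Z}}
\newcommand\cG{\mathcal{G}}
\newcommand\cH{\mathcal{H}}
\newcommand\cO{\mathcal{O}}
\newcommand\cP{\mathcal{P}}
\newcommand\nr{\mathrm{nr}}
\newcommand\adj{\mathrm{adj}}
\newcommand\Gr{\mathrm{Gr}}

\begin{document}

\title{Integral Hodge classes on quadric bundles of arbitrary dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that a quadric bundle over a surface, with smooth total space, satisfies the integral Hodge conjecture in every degree. For bases of higher dimension, we determine exactly the degrees in which the conjecture passes from the base to all quadric bundles. As an application, the conjecture holds for smooth complete intersections of three quadrics. We show that it fails in the middle cohomology of some smooth complete intersection of four quadrics in every even dimension at least four.
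\end{abstract}
\maketitle

\section{Introduction}

For a smooth complex projective variety $X$, write $Hdg^{2k}_\ZZ(X)\subset H^{2k}(X,\ZZ)$ for the group of integral Hodge classes, and put
$$Z^{2k}(X):=\operatorname{coker}\big(CH^k(X)\to Hdg^{2k}_\ZZ(X)\big).$$
We say that $X$ satisfies the integral Hodge conjecture (IHC) if all these groups vanish. By a {\it quadric bundle} of relative dimension $n$ over a smooth variety $B$ we mean a smooth divisor $X\subset\PP(E)$ defined by a quadratic form $q:\mathrm{Sym}^2E\to L$, where $E$ is a vector bundle of rank $n+2$ and $L$ is a line bundle. Nothing is assumed about the fibers.

Li and Tian \cite[Theorem 1.2]{LT16} used Abel--Jacobi maps to prove that $Z^4(X)=0$ for certain fourfolds which are quadric surface bundles over a product of two curves. Their theorem also follows from a result of Colliot-Th\'el\`ene and Voisin \cite[Corollaire 8.2]{CV12}, which gives $Z^4(X)=0$ for all fibrations in quadrics over a surface. Over a threefold this is false: Schreieder \cite{Sc19} found a fourfold with $Z^4\neq0$ which is birational to a conic bundle over $\PP^3$. With rational coefficients, Vial \cite[Proposition 7.4]{Vi13} proved the Hodge conjecture in all degrees when $\dim B\le3$. In this paper we treat integral coefficients in all degrees and all dimensions. Our results are the following.

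\begin{theorem}\label{thm:surface}
Let $X$ be a quadric bundle of any relative dimension $n\ge1$ over a smooth projective variety of dimension at most two. Then $Z^{2k}(X)=0$ for all $k$.
\end{theorem}

\begin{theorem}\label{thm:range}
Fix integers $b\ge3$, $n\ge1$ and $0\le k\le n+b$. Put $j=n+b-k$ and $c=\min(j,b)$. The following are equivalent.
\begin{enumerate}
\item We have $Z^{2k}(X)=0$ for every quadric bundle $X$ of relative dimension $n$ over a smooth projective $b$-fold satisfying the IHC.
\item We have $k\le1$, or $2k<n$, or $n+1-2j\ge 2^c-2c$.
\end{enumerate}
\end{theorem}

\begin{theorem}\label{thm:ci}
Every smooth complete intersection of at most three quadrics satisfies the IHC. For all $r\ge4$ and $m\ge2$, there is a smooth complete intersection $Y$ of $r$ quadrics with $\dim Y=2m$ and $Z^{2m}(Y)\neq0$.
\end{theorem}

\begin{remark}
For $b=3$ and $n\ge5$, Theorem \ref{thm:range} says that the IHC can be lost precisely in the degrees $n\le 2k\le n+6$. All our counterexamples are flat over the base, but some of the bases are irrational. The case $(b,n,k)=(3,1,2)$ is essentially Schreieder's. The case $j=1$ is elementary, and extends to rationally connected fibrations \cite{RC26}.
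\end{remark}

\begin{remark}
Theorem \ref{thm:ci} gives a smooth Fano fourfold of type $(2,2,2,2)$ in $\PP^8$ with $Z^4\neq0$. The rational Hodge conjecture holds for intersections of at most four quadrics \cite{Ka07}. The first assertion of the theorem was known in dimension at most four by \cite{Vo06,CV12}, and the results of \cite{MR26} cover dimension five.
\end{remark}

\subsection{Organization of the paper}
Section 2 recalls the relation between Hodge classes and unramified cohomology and contains a specialization lemma. In Section 3 we compare a quadric bundle with its ambient projective bundle and with its hyperbolic reductions. The counterexamples needed for Theorem \ref{thm:range} are constructed in Section 4. Section 5 deals with four quadrics, by producing a Noether--Lefschetz locus whose closure contains a generically split quadric bundle. The three theorems are deduced in Section 6.

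\section{Hodge classes and unramified cohomology}

\subsection{Notation and conventions}
We use Betti cohomology and Borel--Moore homology. The bundle $\PP(E)$ parametrizes lines in $E$. From now on we also allow quadric bundles with $n=0$ or with quasi-projective base. An integral class of degree $2k$ on a smooth quasi-projective variety $V$ is called Hodge if its rational image lies in $W_{2k}\cap F^k$. Equivalently, this image comes from a rational Hodge class on a smooth compactification. This defines $Z^{2k}(V)$, and the projective bundle and blow-up formulas hold for these groups.

We use the following classical theorems of Tsen--Lang and Springer (see \cite{EKM08}).
\begin{enumerate}
\item[(Q1)] A quadratic form in more than $2^a$ variables over the function field of a complex $a$-fold is isotropic.
\item[(Q2)] Every zero-cycle on an anisotropic quadric has even degree.
\item[(Q3)] If $q_1,q_2$ are forms over a discrete valuation ring with anisotropic reductions, and $t$ is a uniformizer, then $q_1\perp tq_2$ is anisotropic.
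\end{enumerate}

\subsection{The criterion of Colliot-Th\'el\`ene and Voisin}
Let $\cH^p(A)$ be the Zariski sheaf associated with $U\mapsto H^p(U,A)$, and let $H^p_{\nr}(V,A)=H^0(V,\cH^p(A))$. For smooth $V$, this is the group of classes at the generic point having no residue along any divisor of $V$ \cite{BO74}.

\begin{theorem}[{\cite[Th\'eor\`emes 3.1 and 1.1]{CV12}}]\label{thm:CV}
The sheaves $\cH^p(\ZZ)$ are torsion free, and $\cH^p(\ZZ)/N=\cH^p(\ZZ/N)$. If $V$ is smooth and projective and $CH_0(V)$ is supported on a surface, then $Z^4(V)\cong H^3_{\nr}(V,\QQ/\ZZ)$.
\end{theorem}

In particular $H^3_{\nr}(V,\ZZ/N)\subset H^3_{\nr}(V,\QQ/\ZZ)$. One half of their argument applies to open varieties.

\begin{corollary}\label{cor:open}
Let $V$ be smooth and quasi-projective. Then $Z^0(V)=Z^2(V)=0$. If $H^3_{\nr}(V,\QQ/\ZZ)=0$, then $Z^4(V)$ is torsion free.
\end{corollary}

\begin{proof}
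The group $Z^2(V)$ is torsion by the Lefschetz $(1,1)$ theorem on a compactification, and it embeds in the torsion free group $H^2_{\nr}(V,\ZZ)$. In degree four, the Bloch--Ogus spectral sequence gives an exact sequence
$$0\to H^1(V,\cH^3(\ZZ))\to H^4(V,\ZZ)/CH^2(V)\to H^4_{\nr}(V,\ZZ).$$
The last group is torsion free, and the $N$-torsion of the first is a quotient of $H^3_{\nr}(V,\ZZ/N)$.
\end{proof}

\subsection{Specialization}\label{ss:spec}
For a field $F$, put $\widehat F=\bigcup_eF((\varepsilon^{1/e}))$. Extension from $F$ to $\widehat F$ preserves Witt indices and is injective on Galois cohomology. By Hensel's lemma, a form over $F[[\varepsilon]]$ with nondegenerate reduction is isometric to that reduction.

Let $B$ and $T$ be irreducible varieties, let $o\in T$, and put $F=\CC(B)$. A symmetric matrix of regular functions on an open subset of $B\times T$ meeting $B\times\{o\}$ defines forms $q_t$ over $F$, for $t$ in a neighborhood of $o$. The next lemma is a version of Schreieder's method of degenerating to a quadric with a point \cite{Sc19}.

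\begin{lemma}\label{lem:spec}
Assume that $q_o$ is nondegenerate of Witt index $w$. For very general $t\in T$, there is an extension $F'/F$ over which $q_t$ has Witt index $w$. If a nonzero class $\gamma\in H^3(F,\ZZ/2)$ is fixed in advance, we can also require $\gamma_{F'}\neq0$.
\end{lemma}

\begin{proof}
All the data are defined over a countable algebraically closed field $k_0\subset\CC$. Let $t$ be generic over $k_0$. A branch at $o$ of an irreducible curve through $o$ and $t$ gives a point $\tilde t\in T(\CC[[\varepsilon]])$ which is generic over $k_0$ and reduces to $o$. The field $\widehat\CC$ is algebraically closed and has the cardinality of $\CC$. So there is a $k_0$-embedding $\CC\to\widehat\CC$ taking $t$ to $\tilde t$. It extends to an embedding $F\to\widehat F$ which is the identity on $k_0(B)$. This embedding fixes $\gamma$ and takes $q_t$ to a form over $F[[\varepsilon]]$ with reduction $q_o$. It is the required extension.
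\end{proof}

\section{Geometry of quadric bundles}

Let $\pi:X\to B$ be a quadric bundle of relative dimension $n$, contained in $p:P=\PP(E)\to B$. Every fiber of $\pi$ is paved by affine spaces. Its homology therefore lies in even degrees and is algebraic.

\subsection{Comparison with the projective bundle}
We first treat the degrees which are far from the middle.

\begin{proposition}\label{prop:ambient}
Assume that $B$ is projective of dimension $b\ge1$ and satisfies the IHC. Put $j=n+b-k$ and $c=\min(j,b)$. If $2k<n$ or $n+1-2j\ge2^c-2c$, then $Z^{2k}(X)=0$.
\end{proposition}

\begin{proof}
Note that $P$ satisfies the IHC. For any abelian group $A$, proper base change and the weak Lefschetz theorem show that $R^ap_*A\to R^a\pi_*A$ is an isomorphism for $a<n$. Both sheaves vanish for odd $a$. If $2k<n$, we get $H^{2k}(P,\ZZ)\cong H^{2k}(X,\ZZ)$, and we are done.

In the second case we may assume $j\ge1$. The sequence $2^a-2a=0,0,2,8,\dots$ is nondecreasing for $a\ge1$. In particular $2j\le n+1$, so $Rp_*(\QQ/\ZZ)\to R\pi_*(\QQ/\ZZ)$ is an isomorphism after truncation in degrees $\le 2j-1$. Thus restriction identifies the subgroups of $H^{2j}(P,\QQ/\ZZ)$ and $H^{2j}(X,\QQ/\ZZ)$ formed by the classes vanishing on every fiber. Call a homology class {\it vertical} if it is a sum of classes coming from fibers. By Pontryagin duality,
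\begin{equation}\label{eq:vertical}
H_{2j}(X,\ZZ)/(\text{vertical})\xrightarrow{\ \sim\ }H_{2j}(P,\ZZ)/(\text{vertical}).
\end{equation}

We claim that $CH_j(P)$ is generated by cycles on $X$ and cycles in fibers. Let $Z\subset P$ be a $j$-dimensional subvariety whose image $V\subset B$ has dimension $a\ge1$. As $a\le c$, we have $n+2-2(j-a)>2^a$. Repeated use of (Q1) shows that $X_{\CC(V)}$ contains a $(j-a)$-plane. The generic fiber of $Z$ is rationally equivalent in $P_{\CC(V)}$ to a multiple of this plane. Hence $Z$ is equivalent to a cycle on $X$ plus a cycle lying over a proper closed subset of $V$. The claim follows by induction on $a$.

The image in $P$ of a Hodge class $\xi\in H_{2j}(X,\ZZ)$ is algebraic. By the claim and \eqref{eq:vertical}, $\xi$ is the sum of an algebraic class and a vertical class. So it is algebraic.
\end{proof}

\subsection{Hyperbolic reduction}
We recall a standard modification (cf.\ \cite{ABB14,KS18}). Suppose that $n\ge2$ and that $\pi$ has a section, given by a line subbundle $N\subset E$. Since $X$ is smooth, $\pi$ is smooth along the section. Therefore $N^\perp$ is a subbundle of corank one, and $q$ induces a form $\bar q$ on $N^\perp/N$. Let $\bar X\subset\PP(N^\perp/N)$ be its zero locus.

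\begin{lemma}\label{lem:hyp}
The variety $\bar X$ is a quadric bundle of relative dimension $n-2$. If $Z^*(B)=0$, then $Z^{2k}(X)\cong Z^{2k-2}(\bar X)$ for all $k$.
\end{lemma}

\begin{proof}
Locally on $B$ we have $q=uv+\bar q(z)$, and the section is $v=z=0$. The Jacobian criterion shows that $X$ is smooth if and only if $\bar X$ is. Projection from the section is a birational map $X\dashrightarrow\PP(E/N)$. Its inverse $(v:z)\mapsto(-\bar q(z):v^2:vz)$ has base ideal $(v,\bar q)$. So the closure of the graph is both the blow-up of $X$ along the section and the blow-up of $\PP(E/N)$ along the codimension two subvariety $\bar X$. Now compare the two blow-up formulas.
\end{proof}

Conversely, we can add a hyperbolic plane, that is, consider $q+uv$ on $E\oplus\cO_B\oplus L$. We can also replace $X\to B$ by $X\times\PP^e\to B\times\PP^e$. Call a triple $(b,n,k)$ {\it exceptional} if assertion (1) of Theorem \ref{thm:range} fails for it. The two operations give:

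\begin{corollary}\label{cor:prop}
If $(b,n,k)$ is exceptional, then so are $(b,n+2,k+1)$ and $(b+e,n,k+e')$ for $0\le e'\le e$. \qed
\end{corollary}

\section{Non-algebraic classes on quadric bundles}

\subsection{Degrees on the generic fiber}
The first examples show that the use of (Q1) in Proposition \ref{prop:ambient} cannot be improved.

\begin{proposition}\label{prop:degree}
Assume that $3\le c\le j$, that $2j<n+c$, and that $n+1-2j<2^c-2c$. Then $(c,n,n+c-j)$ is exceptional.
\end{proposition}

\begin{proof}
Let $X\subset\PP^c\times\PP^{n+1}$ be a very general hypersurface of bidegree $(c,2)$. It is smooth, and it is flat over $\PP^c$ because $c<n$. By the weak Lefschetz theorem, there is a Hodge class $\xi\in H_{2j}(X,\ZZ)$ with image $[\PP^c\times\PP^{j-c}]$. If $\xi$ were algebraic, the generic fiber $Q=\{q=0\}$ over $F=\CC(t_1,\dots,t_c)$ would carry a $(j-c)$-cycle of degree one.

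Put $a=n+2-2(j-c)$, so that $0<a\le2^c$. The diagonal form given by $a$ distinct squarefree monomials in the $t_i$ is anisotropic by (Q3). Its sum with $j-c$ hyperbolic planes belongs, after homogenization, to our linear system. By Lemma \ref{lem:spec}, $q$ has Witt index $w\le j-c$.

Let $q'$ be the anisotropic part of $q$. Over $F(u_1,\dots,u_w)$, the form $q$ contains the anisotropic subform $q'\perp\langle u_1,\dots,u_w\rangle$ of codimension $w$. Intersect our cycle with the $w$ corresponding hyperplanes and with $j-c-w$ further ones. This gives a zero-cycle of degree one on an anisotropic quadric, contradicting (Q2).
\end{proof}

The next example uses the index argument of Hassett--Tschinkel and Totaro (see \cite{To13}).

\begin{proposition}\label{prop:double}
The triple $(3,2,3)$ is exceptional.
\end{proposition}

\begin{proof}
Let $X$ be the double cover of $B=(\PP^1)^3$ branched along a very general surface of tridegree $(6,4,4)$. It is a quadric bundle of relative dimension zero. By Corollary \ref{cor:prop}, it suffices to show that $Z^4(X)\neq0$.

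Since $H^2(X,\cO_X)=0$, all classes in $H_2(X,\ZZ)$ are Hodge. The branch surface is ample and lifts to $X$, so $H_2(X,\ZZ)\to H_2(B,\ZZ)$ is onto. Thus some Hodge class has degree one over the first factor. If this class were algebraic, then by specialization the double cover
$$z^2=t_0t_1(t_0x_0^2-t_1x_1^2)^2(t_0y_0^2-t_1y_1^2)^2$$
would contain an integral curve of odd degree over the $t$-line. But $t_1/t_0$ is a square on every curve dominating this line, whether or not one of the two brackets vanishes on the curve. So the degree is even.
\end{proof}

\subsection{Classes of degree four}
The remaining exceptional triples will be derived from $(3,n,2)$ with $1\le n\le4$. For $n\le3$ we use a Pfister neighbor, as in \cite{CO89}.

\begin{proposition}\label{prop:pfister}
The triples $(3,n,2)$ with $n=1,2,3$ are exceptional.
\end{proposition}

\begin{proof}
Let $S=C_1\times C_2$ be a product of non-isogenous elliptic curves. Choose a line bundle $L_i$ of order two on $C_i$, and let $a_i\in\CC(C_i)^*$ define the corresponding \'etale double cover. The class $a_1\cup a_2\in H^2(S,\ZZ/2)$ is not the class of a divisor, so the symbol $\beta=(a_1,a_2)$ is nonzero over $\CC(S)$. The threefold $B=S\times\PP^1$ satisfies the IHC. Over $F=\CC(B)$, the symbol $\gamma=(a_1,a_2,t_1/t_0)$ is nonzero, because its residue along $t_1=0$ is $\beta$.

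For a binary quadratic form $g(t_0,t_1)$, consider
$$q_g=\langle1,a_1,a_2,a_1a_2,t_0t_1g\rangle\quad\text{on}\quad E=\cO\oplus L_1\oplus L_2\oplus L_1L_2\oplus\cO_{\PP^1}(-2).$$
Its zero locus $X_g$ is smooth when $t_0t_1g$ has simple roots. The class $\gamma$ can ramify on $X_g$ only along the two divisors over $t_0t_1=0$. On each of them the norm form $\langle1,a_1,a_2,a_1a_2\rangle$ is isotropic, so the residue $\beta$ vanishes. Hence $\gamma\in H^3_{\nr}(X_g,\ZZ/2)$.

For $g=t_0t_1$, the form $q_g$ is nondegenerate and isotropic over $F$. It therefore has a nondegenerate isotropic subform of rank $n+2$. This subform lives on the generic kernel of a map $\lambda_o:E\to A^{\oplus(3-n)}$, where the line bundle $A$ may be chosen with $E^\vee\otimes A$ globally generated.

Now let $g$ and $\lambda:E\to A^{\oplus(3-n)}$ be very general. Then $\lambda$ is surjective, since its degeneracy locus has expected codimension $n+3>3$. By Bertini's theorem, $X=X_g\cap\PP(\ker\lambda)$ is a quadric bundle of relative dimension $n$. It is flat: no fiber of $X_g$ contains a $\PP^3$, and a fiber contains at most a one-dimensional family of planes. The class $\gamma$ restricts to an unramified class on $X$. Apply Lemma \ref{lem:spec} with $o=(t_0t_1,\lambda_o)$. We get a field $F'$ over which $\gamma$ is nonzero and the generic fiber of $X$ is rational. So $\gamma$ is nonzero over $\CC(X)$.

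The fibers of $X\to S$ are rationally chain connected, so $CH_0(X)$ is supported on a surface. Theorem \ref{thm:CV} gives $Z^4(X)\neq0$.
\end{proof}

For $n=4$ we use the Albert form of an unramified algebra of the kind constructed by Gabber \cite{Ga02}. Hotchkiss \cite{Ho22} used such algebras to disprove the IHC for Severi--Brauer varieties. The divisibility at the end of the proof is known; see \cite{Ka91}.

\begin{proposition}\label{prop:albert}
The triple $(3,4,2)$ is exceptional.
\end{proposition}

\begin{proof}
Let $C$ be an elliptic curve over $k_0=\overline\QQ$, and let $a_1,a_2\in k_0(C)^*$ define a basis of $H^1(C,\ZZ/2)$. For algebraically independent $\lambda_1,\lambda_2\in\CC$, let $C_i$ be the elliptic curve $y_i^2=x_i(x_i-1)(x_i-\lambda_i)$. The threefold $B=C\times C_1\times C_2$ satisfies the IHC. Indeed, each K\"unneth component of a class of degree four is the product of a point class on one factor with a class of degree two on the other two. Consider
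$$q=\langle a_1,a_2\rangle\perp x_1\langle1,a_1\rangle\perp x_2\langle1,a_2\rangle .$$
All the coefficients have even divisors. So $q$ extends to a nondegenerate $\cO_B$-valued form on a sum $E$ of six $2$-torsion line bundles, with $\det E$ trivial. Let $X\to B$ be the resulting smooth family of four-dimensional quadrics, and let $Q$ be its generic fiber.

The form $q$ is anisotropic. To see this, choose a $k_0$-embedding $\CC\to\widehat\CC$ with $\lambda_i\mapsto\varepsilon\lambda_i$, as in \S\ref{ss:spec}. Put $K=\CC(C)(u_1,u_2)$. The embedding extends to $\CC(B)\to\widehat K$, by the identity on $k_0(C)$ and
$$x_i\mapsto u_i^2+1,\qquad y_i\mapsto u_i(u_i^2+1)\sqrt{1-\varepsilon\lambda_i/(u_i^2+1)}.$$
The image of $q$ is defined over $K$, where it is anisotropic by (Q3) applied at $u_i=\sqrt{-1}$.

The bundle $\cO_X(-1)^\perp/\cO_X(-1)$ has structure group $SO_4(\CC)$. Let $\xi\in H^4(X,\ZZ)$ be its Euler class. After a finite \'etale base change, $X$ becomes a product and $\xi$ is pulled back from the quadric factor. Hence $\xi$ is Hodge. Let $l,l'$ be the classes of the two families of planes in a geometric fiber. On a plane $\PP(U)$, the class $\xi$ restricts to $\pm c_2(U/\cO(-1))=\pm1$, with the sign determined by the family. Thus $\xi\cdot(l-l')=\pm2$.

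By Albert's theorem, the even Clifford algebra of $q$ is a product of two division algebras of degree four. Swan's computation of $K_0(Q)$ \cite{Sw85} then says that its image in $K_0(\overline Q)$ is generated by the $\cO(a)$ and by $4S_+$, $4S_-$. Here $S_\pm$ are the spinor bundles, that is, the two tautological bundles on $\overline Q=\Gr(2,4)$. The homomorphism $x\mapsto\mathrm{ch}_2(x)\cdot(l-l')$ vanishes on $\cO(a)$ and takes the values $\pm1$ on $S_\pm$. Applying it to $\cO_Z$, we find that $Z\cdot(l-l')$ is divisible by four for every surface $Z\subset Q$. So $\xi$ is not algebraic.
\end{proof}

\section{Intersections of four quadrics}

Fix $m\ge2$ and put $k=m+3$. Let $x_0,\dots,x_3$ be coordinates on $\PP^3$, and put $F=\CC(\PP^3)$, $D_i=\{x_i=0\}$ and $\Pi_i=\prod_{l\ne i}x_l$. For a symmetric matrix $M$ of linear forms, of size $2m+1$, set
$$q_M=x_0y_0^2+\dots+x_3y_3^2+z^tM(x)z .$$
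This defines a hypersurface $X_M\subset\PP^3\times\PP^{2m+4}$ of dimension $2k$, and a web of quadrics with base locus $Y_M\subset\PP^{2m+4}$. We call $M$ {\it regular} if $Y_M$ is smooth of dimension $2m$ and if, on each $D_i$, the curve $\det M=0$ is smooth and has normal crossings with the triangle $\Pi_i=0$. A general $M$ is regular, and $X_M$ is smooth for regular $M$.

Put $W=\bigcup D_i$ and $T=\PP^3\setminus W$. Let
$$\gamma=(x_1/x_0,\,x_2/x_0,\,x_3/x_0)\in H^3(T,\ZZ/2).$$
This class is nonzero over $F$. Its residue along $D_0$ is $\beta_0=(x_1/x_3,x_2/x_3)$, and its residues $\beta_i$ along the other planes have the same shape.

\subsection{A criterion}
We first show how $\gamma$ can produce a non-algebraic class in the middle degree.

\begin{proposition}\label{prop:criterion}
Let $M$ be regular. Assume that
\begin{enumerate}
\item[(a)] each $\beta_i$ vanishes over $\CC(D_i)(\sqrt{\Pi_i\det M})$;
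\item[(b)] over some extension $F'$ of $F$, the form $q_M$ has Witt index $m+2$ and $\gamma$ is nonzero.
\end{enumerate}
Then $Z^{2k}(X_M)\neq0$.
\end{proposition}

\begin{proof}
Write $X=X_M$, and let $h$ be the hyperplane class of $\PP^{2m+4}$. Put $\theta=\gamma\cup h^{m+1}\in H^{2k-1}(X_T,\ZZ/2)$.

\smallskip
\noindent{\bf Step 1.} {\it The boundary $\partial\theta\in H_{2k}(X_W,\ZZ/2)$ is algebraic.}
By (a), there is a dense affine open $U_i\subset D_i\setminus\{\Pi_i\det M=0\}$ such that $\beta_i$ vanishes on the \'etale double cover $\rho:\tilde U_i\to U_i$ defined by $\Pi_i\det M$. Over $U_i$, the bundle $X$ is the cone over a smooth family $\pi':X_i'\to U_i$ of quadrics of dimension $2m+2$. We have $R^{2m+2}\pi'_*\ZZ/2=\rho_*\ZZ/2$, and $h^{m+1}$ corresponds to the section $1$. The class $\beta_i\cup h^{m+1}$ on $X'_i$ lies in the second step of the Leray filtration. In the graded piece it is represented by $\rho^*\beta_i=0$. The third step vanishes because $U_i$ is an affine surface. Hence $\beta_i\cup h^{m+1}=0$ on $X_i'$.

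On the complement of the vertices in $X_{U_i}$, the class $\partial\theta$ is the pullback of $\beta_i\cup h^{m+1}$, so it vanishes. The vertices form surfaces, and $k>2$. Therefore $\partial\theta$ comes from $H_{2k}(X_C,\ZZ/2)$, where $C$ is the curve $W\setminus\bigcup U_i$.

By (Q1), at each generic point of $C$ the form is a sum of a zero form, hyperbolic planes and an anisotropic form of rank at most two. So $X_C$ has a filtration by closed subsets whose successive differences are affine spaces or products of an affine space and a smooth curve. These pieces have algebraic homology in even degrees. By the localization sequence, so does $X_C$.

\smallskip
\noindent{\bf Step 2.} {\it The Hodge class.}
Choose an integral $k$-cycle $Z$ on $X_W$ representing $\partial\theta$. Its class in $X$ vanishes modulo two, so $[Z]=2\xi$ for an integral Hodge class $\xi$. Suppose that $\xi=[Z']$ is algebraic, and let $A$ be the union of the supports of $Z$ and $Z'$. There is then a class $\eta\in H^{2k-1}(X\setminus A,\ZZ)$ with boundary $[Z-2Z']$. On $X_T\setminus A$, the class $\eta-\theta$ modulo two has zero boundary, so it extends to $X$. But $H^{2k-1}(X,\ZZ/2)=0$ by the weak Lefschetz theorem. Thus
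\begin{equation}\label{eq:eta}
\eta\equiv\gamma\cup h^{m+1}\pmod 2\quad\text{on }X_T\setminus A.
\end{equation}

\noindent{\bf Step 3.} {\it Integration over linear spaces.}
Let $\Gr$ be the Grassmannian of $(m+2)$-planes in $\PP^{2m+4}$. Let $\cG\subset\PP^3\times\Gr$ be the open set of pairs $(x,K)$ with $K\cap A_x=\emptyset$ and $K\not\subset X_x$. The pairs violating the first condition form a set of dimension at most $k+\dim\Gr-(m+2)=\dim\Gr+1$. The second condition can fail only if $X_x$ is singular and $K$ is special. So the complement of $\cG$ has codimension at least two, and
$$H^3_{\nr}(\cG,\ZZ)=H^3_{\nr}(\PP^3\times\Gr,\ZZ)=0.$$
Integrate $\eta$ along the flat proper family of $(m+1)$-dimensional quadrics $K\cap X_x$. The resulting class $\eta_{\cG}\in H^3(\cG,\ZZ)$ is Zariski locally trivial.

Let $G$ be the variety of pairs $(x,\Lambda)$, where $x\in T$, the quadric $X_x$ is smooth, and $\Lambda\subset X_x$ is an $(m+1)$-plane disjoint from $A_x$. For general $x$ we have $\dim A_x\le m$ and $\dim X_x=2m+3$. By homogeneity of $X_x$, the variety $G$ is dense and open in the relative orthogonal Grassmannian. Integrating $\eta$ along $\Lambda$ gives $\eta_G\in H^3(G,\ZZ)$, and $\eta_G\equiv\gamma$ modulo two by \eqref{eq:eta}.

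We have $\Lambda^\perp\cap X_x=2\Lambda$ as cycles. So $2\eta_G$ is the pullback of $\eta_{\cG}$ under $(x,\Lambda)\mapsto(x,\Lambda^\perp)$. As $\cH^3(\ZZ)$ is torsion free, $\eta_G$ vanishes generically. Hence $\gamma$ vanishes over $\CC(G)$. The generic fiber of $G\to\PP^3$ becomes rational over $F'$, because $q_M$ is split there. It follows that $\gamma_{F'}=0$, contrary to (b).
\end{proof}

\subsection{A degeneration}
Condition (a) is a Noether--Lefschetz condition on four double planes. To obtain (b) from Lemma \ref{lem:spec}, we need a component of this locus whose closure contains a split form.

Put $s=2m-3$, and let $I=\{m,\dots,2m-3\}\subset\ZZ/s$, a set with $m-2$ elements. Let $\cP$ be the vector space of data $p=(\ell,a,v,N,N')$ as follows, all entries being linear forms on $\PP^3$:
\begin{itemize}
\item $\ell=(\ell_0,\dots,\ell_3)$, and $a=(a_{il})$ is a symmetric $4\times4$ matrix with zero diagonal;
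\item $v$ is an $s\times4$ matrix with columns $v_0,\dots,v_3$;
\item $N,N'$ are symmetric matrices indexed by $\ZZ/s$, with $N$ vanishing on $I\times I$ and $N'$ vanishing outside $I\times I$.
\end{itemize}
For $\tau\in\CC$, put
$$M(\tau,p)=\begin{pmatrix}\operatorname{diag}(x_i+\tau^2\ell_i)+\tau a&\tau v^t\\ \tau v&N+\tau N'\end{pmatrix}.$$
For fixed $\tau\ne0$, every symmetric matrix occurs in this way. For $\tau=0$, the form $q_M$ is the sum of $N$ and four hyperbolic planes $\langle x_i,x_i\rangle$. If $\det N\ne0$, it is thus nondegenerate of Witt index $4+(m-2)=m+2$.

On $D_i$ we can extract a factor $\tau$ from both the $i$-th row and the $i$-th column. So $\det M(\tau,p)|_{D_i}=\tau^2g_i(\tau,p)$ for a polynomial $g_i$, and
\begin{equation}\label{eq:g}
g_i(0,p)=\Pi_i\big(\ell_i\det N-v_i^tN^{\adj}v_i\big)-\det N\sum_{l\neq i}a_{il}^2\,\Pi_i/x_l .
\end{equation}

We will test open conditions on the following matrix $N_0$. Choose general linear forms $\mu_b$, $b\in\ZZ/s$, and define
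$$z^tN_0z=2\sum_b\mu_bz_bz_{b+m-1}.$$
Then $N_0$ vanishes on $I\times I$. The pairs $\{b,b+m-1\}$ form a single cycle of odd length $s$, so $\det N_0=2\prod\mu_b$.

\begin{lemma}\label{lem:ADE}
For general $p$, the plane curves $\Pi_i\,g_i(0,p)=0$ have only ADE singularities.
\end{lemma}

\begin{proof}
The condition is open, so we take $v=0$ and $N=N_0$, with $a$ and $\ell$ general. On the side $x_l=0$ of the triangle we have $g_i=-a_{il}^2\det N_0\cdot\Pi_i/x_l$. This has simple zeros, two of which are vertices, and one double zero. At the double zero, $\partial_lg_i\ne0$ for general $\ell_i$. So the singularities on the triangle are of types $A_1$, $D_4$ and $A_3$. Away from the triangle, the curve consists of $s$ general lines and a quartic. As $\ell_i$ varies, the quartic moves without base points there. By Bertini's theorem we only get nodes.
\end{proof}

\subsection{The infinitesimal computation}
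Let $R_i=\bigoplus_d R_i^d$ be the homogeneous coordinate ring of $D_i$. In this subsection $g_i=g_i(0,p)$, and $\dot g_i$ is its derivative in a direction $\dot p\in\cP$. Let $J_i\subset R_i$ be the ideal generated by the three forms $x_l\partial_lg_i$, $l\ne i$.

\begin{lemma}\label{lem:inf}
For general $p$, there are linear forms $\phi_i$ on $R_i^{3m}/J_i^{3m}$ such that the following map is surjective:
\begin{equation}\label{eq:inf}
\cP\to\bigoplus_{i=0}^3(R_i^{m-1})^\vee,\qquad\dot p\mapsto\big(w\mapsto\phi_i(w\dot g_i)\big)_i .
\end{equation}
\end{lemma}

\begin{proof}
Let $\cP^\circ\subset\cP$ be the open set where the generators of each $J_i$ have no relation with coefficients of degree $m-1$. Over $\cP^\circ$ the tuples $(\phi_i)$ form a vector bundle, on which surjectivity is an open condition. So one example over $\cP^\circ$ suffices. We take $a=0$. Then $g_i=\Pi_iG_i$, where $G_i=\ell_i\det N-v_i^tN^{\adj}v_i$. Moreover $J_i=\Pi_iJ_i'$, where $J'_i$ is generated by the forms $G_i+x_l\partial_lG_i$.

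Suppose first that $m=2$. For general data, $G_i=\ell_iN-v_i^2$ is a general conic. The three generators of $J_i'$ have no common zero, as the example $\sum x_l^2$ shows. So $p\in\cP^\circ$, and $R_i/J'_i$ is Gorenstein with socle in degree three. Varying $\ell_i$ and $v_i$ changes only $G_i$, and produces all conics through the point $N=v_i=0$. These conics span $R_i/J'_i$ in degree two. It suffices to choose $\phi_i$ so that $\phi_i(\Pi_i\,\cdot\,)$ is nonzero on the socle.

Now let $m\geq3$. We use evaluation at nodes, an idea taken from \cite{Vo06}.

\smallskip
\noindent{\bf Step 1.} {\it Reduction to an arrangement of lines.}
Take $N=N_0$ and $v_i=\varepsilon u_i$, with $\ell_i$ and $u_i$ general. At $\varepsilon=0$, the curve $g_i=0$ is a union of $2m+1$ lines in general position. This point lies in $\cP^\circ$. Indeed, a relation gives a polynomial vector field of degree $m$ which kills $g_i$, and hence a section of $T_{D_i}(m-1)$ tangent to all the lines. On each line it is a section of $\cO_{\PP^1}(m+1)$ with $2m$ zeros. So it vanishes on all the lines, and is zero. The vector field is then a multiple of the Euler field, and it is zero because it kills $g_i$.

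We use the tangent directions $\dot N$ and $\dot v_i/\varepsilon$. As $\varepsilon\to0$, the resulting derivatives tend to $\dot g_i=\Pi_i\dot G_i$, where
$$\dot G_i=\ell_i\operatorname{tr}(N_0^{\adj}\dot N)-2u_i^tN_0^{\adj}\dot v_i .$$
Surjectivity for these limits implies surjectivity for small $\varepsilon\ne0$.

Let $\Sigma_i\subset D_i$ be the set of nodes of the following $m+1$ lines:
$$\ell_i,\mu_0,\dots,\mu_{m-1}\quad(i=0,1),\qquad\ell_i,\mu_{m-1},\dots,\mu_{2m-2}\quad(i=2,3).$$
Fix homogeneous coordinates for these points. Evaluation identifies $R_i^{m-1}$ with $\CC^{\Sigma_i}$, since a product of $m-1$ of the lines is nonzero at exactly one node. Let $\phi_i$ be the sum of the evaluations at $\Sigma_i$. It vanishes on $J_i^{3m}$. It remains to prove that the linear forms
$$(\dot N,\dot v)\mapsto\dot G_i(\nu),\qquad 0\le i\le3,\ \nu\in\Sigma_i,$$
are linearly independent.

\smallskip
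\noindent{\bf Step 2.} {\it The kernels at the nodes.}
The kernel of $N_0$ is given by the equations
$$\mu_bz_b+\mu_{b+m-1}z_{b+1}=0,\qquad b\in\ZZ/s.$$
Suppose that exactly two of the forms vanish at $\nu$, say $\mu_b$ and $\mu_c$ with $b<c\le b+m-2$. The odd cycle then breaks into two paths, and exactly one of them has an odd number of vertices. So the kernel is a line. Solving the equations shows that a generator $\kappa_\nu$ has support exactly the interval $[c-m+2,b]\subset\ZZ/s$. Call an interval {\it short} if it has at most $m-2$ elements; all these supports are short. At the nodes on $\ell_i$ the kernel is also a line, because $\det N_0$ has a simple zero. In all cases $N_0^{\adj}(\nu)$ is a nonzero multiple of $\kappa_\nu\kappa_\nu^t$. Up to a nonzero factor,
\begin{equation}\label{eq:node}
\dot G_i(\nu)=\ell_i(\nu)\,\kappa_\nu^t\dot N(\nu)\kappa_\nu-2\big(u_i(\nu)^t\kappa_\nu\big)\big(\dot v_i(\nu)^t\kappa_\nu\big),
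\end{equation}
and $u_i(\nu)^t\kappa_\nu\neq0$ since $u_i$ is general.

Put $e_0=e_1=1$ and $e_2=e_3=m-1$. From the formula for the supports, $\Sigma_i$ consists of:
\begin{enumerate}[(i)]
\item one node with support $\{m-e_i\}$;
\item $\binom{m-1}2$ nodes whose supports are distinct short intervals containing $e_i$;
\item $m-2$ nodes whose supports form a strictly increasing chain in $I$;
\item $m$ nodes on $\ell_i$.
\end{enumerate}
Explicitly, for $i=0,1$, type (i) is $\mu_0=\mu_{m-1}=0$, type (ii) comes from $\mu_1,\dots,\mu_{m-1}$, and type (iii) lies on $\mu_0$. For $i=2,3$, type (i) is $\mu_{2m-2}=\mu_{m-1}=0$, type (ii) comes from $\mu_{m-1},\dots,\mu_{2m-3}$, and type (iii) lies on $\mu_{2m-2}=\mu_1$.

\smallskip
\noindent{\bf Step 3.} {\it Independence.}
No short interval contains both $1$ and $m-1$, and $I$ contains neither. Also, a short interval which contains the two ends of another short interval contains all of it. Consider a linear relation among the forms \eqref{eq:node}. We eliminate the four types in order.

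First let $\dot v_i$ be $\ell_i$ times the basis vector with index $m-e_i$, all other derivatives being zero. Only the node of type (i) in $\Sigma_i$ contributes, so its coefficient vanishes.

Next suppose that some node of type (ii) has a nonzero coefficient. Choose one whose support $[d,d']$ is maximal. Let $\dot N$ have an arbitrary linear form in the positions $(d,d')$ and $(d',d)$, and zeros elsewhere, and let $\dot v=0$. This is allowed, because $(d,d')\notin I\times I$. Nodes of types (iii) and (iv) do not contribute. By maximality, only the nodes of type (ii) with support exactly $[d,d']$ can contribute. There are two of them, one on each of the two planes $D_i$ with $e_i\in[d,d']$. They are distinct points of $\PP^3$, so linear forms separate them. Both coefficients must vanish, a contradiction.

Now let $\dot v_i$ be $\ell_i$ times an arbitrary constant vector. The vectors $\kappa_\nu$ of type (iii) in $\Sigma_i$ are independent, so their coefficients vanish. Finally, the vectors of type (iv) in $\Sigma_i$ are eigenvectors of the regular pencil $N_0|_{\{x_i=\ell_i=0\}}$ for distinct eigenvalues. They are independent too, and varying $\dot v_i$ freely finishes the proof.
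\end{proof}

\subsection{Killing the four residues}
We now apply Green's density argument \cite[\S5.3.4]{Vo03} along the boundary $\tau=0$. For its use on smooth quadric surface bundles, see \cite{HPT18}.

\begin{theorem}\label{thm:four}
For every $m\ge2$, some regular matrix $M$ satisfies conditions {\rm(a)} and {\rm(b)} of Proposition \ref{prop:criterion}. In particular $Z^{2m+6}(X_M)\neq0$.
\end{theorem}

\begin{proof}
Consider the double covers of $D_i$ branched along $f_i=\Pi_i\,g_i(\tau,p)$. Near a general point of $\{\tau=0\}$ they have only rational double points, by Lemma \ref{lem:ADE}. Locally, such a family has a simultaneous minimal resolution after a finite surjective base change \cite[Theorem 4.28]{KM98}. Normalize the new base and pass to a general point above $\{\tau=0\}$. We obtain a polydisc $\Delta$ with coordinates $(\sigma,p)$, where $\tau=\sigma^e$, and four smooth families of projective surfaces $S_i(\sigma,p)$ over $\Delta$. We may assume that Lemma \ref{lem:inf} applies at the center $(0,p_0)$, that $\det N\neq0$ on $\Delta$, and that $M(\sigma^e,p)$ is regular whenever $\sigma\ne0$. The groups $H^2(S_i,\ZZ)$ are constant over $\Delta$. The surfaces are simply connected, being deformation equivalent to smooth double planes.

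\smallskip
\noindent{\bf Step 1.} {\it The residues are topologically constant.}
Let $\sigma\ne0$, and let $S_i^\circ\subset S_i$ be the preimage of $\{\Pi_i\ne0\}$. The class $\beta_i$ has no residue on $S_i$. Along the sides of the triangle this holds because the ramification index is two. Near a node of the double plane, $\beta_i$ can be written as a symbol $(x,u)$ with $u$ a unit, so its residue on the exceptional curve is trivial. Hence $\beta_i\in H^2(S_i^\circ,\ZZ/2)$ extends to a class $\bar\beta_i\in H^2(S_i,\ZZ/2)$, which lifts to $H^2(S_i,\ZZ)$.

Choose $\bar\beta_i$ at one point. The pairs $(S_i,S_i^\circ)$ form a locally trivial family over $\{\sigma\neq0\}$, so the same constant class works at all such points. Therefore condition (a) holds at every point with $\sigma\ne0$ where each $\bar\beta_i$ has an integral lift of type $(1,1)$.

\smallskip
\noindent{\bf Step 2.} {\it The variation of Hodge structure.}
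We work at $(0,p_0)$. The canonical bundle of $S_i$ is the pullback of $\cO(m-1)$, so $H^{2,0}(S_i)=R_i^{m-1}$. Consider
$$\overline\nabla:\cP\otimes R_i^{m-1}\to H^{1,1}(S_i)=H^1(S_i,T_{S_i}(m-1)),$$
which is multiplication with the Kodaira--Spencer class. We claim that if $\sum\dot p\otimes w$ lies in its kernel, then $\sum w\dot g_i\in J_i$.

Let $U\subset D_i$ be the complement of the finitely many singular points of $f_i=0$. Over $U$, the surface $S_i$ is the hypersurface $y^2=f_i$ in the total space of $\cO(m+2)$. The Kodaira--Spencer class restricts to the coboundary of $\dot f_i$ in its normal sequence. The invariant part of the direct image of this sequence is
$$0\to T_U(-\log f_i)\to\cO_U(1)^{\oplus3}\xrightarrow{(\partial_lf_i)}\cO_U(2m+4)\to0 .$$
Twisting by $m-1$, we get $\sum w\dot f_i=\sum_lC_l\,\partial_lf_i$ for some sections $C_l$ over $U$, and these are polynomials. Reducing modulo $x_l$ shows that $C_l=x_lB_l$. Dividing by $\Pi_i$ gives $\sum w\dot g_i=\sum_lB_l(g_i+x_l\partial_lg_i)$. This lies in $J_i$ by Euler's formula, which proves the claim.

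It follows that there are classes $\lambda_i\in H^{1,1}(S_i)$ with $\langle\lambda_i,\overline\nabla_{\dot p}w\rangle=\phi_i(w\dot g_i)$. By Lemma \ref{lem:inf}, the map $\cP\to\bigoplus H^{2,0}(S_i)^\vee$ defined by $\lambda=(\lambda_i)$ is surjective. This condition is Zariski open in $\lambda$, so we may take $\lambda$ real.

\smallskip
\noindent{\bf Step 3.} {\it Conclusion.}
A class $\lambda'\in H:=\bigoplus H^2(S_i,\RR)$ is of type $(1,1)$ at $(\sigma,p)$ if and only if it pairs to zero with a holomorphic frame of $\bigoplus H^{2,0}(S_i)$. These equations are linear in $\lambda'$ and holomorphic in $(\sigma,p)$. They hold at $(\lambda,0,p_0)$, where their differential in $p$ is surjective. By the implicit function theorem, for every $\lambda'$ near $\lambda$ there is a holomorphic arc $\sigma\mapsto(\sigma,p(\sigma))$, defined around $\sigma=0$, along which $\lambda'$ is of type $(1,1)$. The same then holds for all $\lambda'$ in an open cone of $H$. Such a cone contains an integral class congruent to $(\bar\beta_i)$ modulo two.

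Along the arc of this class, the matrices $M_\sigma=M(\sigma^e,p(\sigma))$ with $\sigma\ne0$ are regular and satisfy (a). The Zariski closure of $\{M_\sigma\}$ is irreducible and contains $M_0$. All but countably many $M_\sigma$ are very general in this closure. Since $q_{M_0}$ is nondegenerate of Witt index $m+2$, they satisfy (b) by Lemma \ref{lem:spec}.
\end{proof}

\section{Proof of the main theorems}

\begin{proof}[Proof of Theorem \ref{thm:surface}]
After taking a product with a projective space, we may assume that the base is a surface $S$. Proposition \ref{prop:ambient} covers the cycle dimensions $j$ with $2j\le n+1$. The remaining degrees satisfy $2k\le n+2$. We prove by induction on $n$ that $Z^{2k}(X)=0$ in this range, for every quadric bundle $X$ over the complement $S^\circ$ of a finite subset of $S$. Note that $Z^*(S^\circ)=0$.

The case $k\le1$ is Corollary \ref{cor:open}. For $n\le2$ this leaves $n=k=2$, where we argue as in \cite{CV12}. Let $Q$ be the generic fiber, a quadric surface over $F=\CC(S)$. By \cite[Theorem 5]{KRS98}, every class in $H^3(F(Q),\QQ/\ZZ)$ which is unramified on $Q$ comes from $H^3(F,\QQ/\ZZ)=0$. So $H^3_{\nr}(X,\QQ/\ZZ)=0$, and $Z^4(X)$ is torsion free. It is also torsion, because the Hodge conjecture holds for uniruled fourfolds \cite{BS83}.

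Let $n\ge3$. By (Q1) there is a rational section, and it is regular outside a finite set. Let $X'$ be obtained by removing the fibers over this set. The homology of these fibers is algebraic, so $Z^{2k}(X)\to Z^{2k}(X')$ is injective. By Lemma \ref{lem:hyp} we have $Z^{2k}(X')\cong Z^{2k-2}(\bar X')$, which vanishes by induction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:range}]
Proposition \ref{prop:ambient} and the Lefschetz $(1,1)$ theorem show that (2) implies (1). Assume now that
$$k\ge2,\qquad 2k\ge n,\qquad n+1-2j<2^c-2c.$$
We must show that $(b,n,k)$ is exceptional.

Suppose that $2j\le n+2$. If $c\ge3$, then $(c,n,n+c-j)$ is exceptional by Proposition \ref{prop:degree}. If $c\le2$, then $c=j$, and the inequalities force $j=n=2$. In this case Proposition \ref{prop:double} applies. In both cases the example concerns $j$-cycles, and Corollary \ref{cor:prop} with $e'=e$ raises the dimension of the base to $b$.

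Suppose that $2j\ge n+3$. Put $k_0=\min(k,\lfloor(n+3)/2\rfloor)$. Then $k_0\ge2$, and $n_0=n-2k_0+4$ lies between $1$ and $4$. By Propositions \ref{prop:pfister} and \ref{prop:albert}, the triple $(3,n_0,2)$ is exceptional. Adding $k_0-2$ hyperbolic planes shows that $(3,n,k_0)$ is exceptional. We have $k_0\le k$ and $n+3-k_0\le j$, that is, $0\le k-k_0\le b-3$. Corollary \ref{cor:prop} finishes the proof.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:ci}]
The case of one quadric is clear. Let $Y\subset\PP^N$ be a smooth complete intersection of quadrics $q_1,\dots,q_r$, with $r\ge2$. Then $X=\{\sum x_iq_i=0\}\subset\PP^{r-1}\times\PP^N$ is a quadric bundle over $\PP^{r-1}$. By the Cayley trick \cite[\S3.1]{Ji19}, the integral Chow motive of $X$ is the sum of Tate motives and the motive of $Y$ twisted by $r-1$. Hence
$$Z^{2a}(Y)\cong Z^{2a+2r-2}(X)\qquad\text{for all }a.$$
So the case $r\le3$ follows from Theorem \ref{thm:surface}, and the case $r=4$ from Theorem \ref{thm:four}.

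It remains to pass from $r$ to $r+1$. Let $\dim Y=2m$, and let $\xi\in Hdg^{2m}_\ZZ(Y)$ be non-algebraic. For a very general quadratic form $g$, the double cover $Y_g=\{w^2=g\}$ of $Y$ is a smooth complete intersection of $r+1$ quadrics. Suppose that the pullback of $\xi$ to $Y_g$ is algebraic. Specialize $g$ to the square of a general linear form. Then $Y_g$ becomes the union of two copies $Y^\pm$ of $Y$, glued along a smooth hyperplane section $H$. By specialization of cycles,
$$\xi^++\xi^-=[Z^+]+[Z^-]\quad\text{in }H_{2m}(Y^+\cup Y^-,\ZZ),$$
where $\xi^\pm$ are the two copies of $\xi$ and $Z^\pm$ are cycles on $Y^\pm$. By the Mayer--Vietoris sequence, $\xi-[Z^+]$ comes from $H_{2m}(H,\ZZ)\cong H^{2m-2}(H,\ZZ)$. By the weak Lefschetz theorem, this group is generated by a linear section. So $\xi$ is algebraic, a contradiction.
\end{proof}

\end{document}
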